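\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{intro}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\G}{\Gamma}
\newcommand{\Si}{\Sigma}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\al}{\alpha}
\newcommand{\dd}{\partial}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Rel}{\operatorname{Rel}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\bc}{\mathbf c}
\newcommand{\se}{\mathsf e}
\newcommand{\sF}{\mathsf f}
\newcommand{\sH}{\mathsf h}

\title{Optimal homological stability for the mapping class group with symplectic coefficients}
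\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for Schur functors of the rational first homology of a surface, and for irreducible symplectic representations, the degree of the coefficient system in Boldsen's stability theorem can be replaced by the number of rows of the partition. The resulting range for genus stabilization is sharp. It gives uniform twisted stability with the optimal slope $1/3$.
\end{abstract}

\section*{Introduction}

For a compact connected oriented surface $F$ with non-empty boundary, let $\G(F)$ be its mapping class group relative to the boundary. We write $\G_{g,r}=\G(F_{g,r})$, where $F_{g,r}$ has genus $g$ and $r$ boundary circles. As in \cite{Bol}, the surfaces $\Si_{0,1}F$ and $\Si_{1,-1}F$ are obtained by attaching a pair of pants along one, respectively two, boundary circles. The surface $\Si_{1,0}F=\Si_{1,-1}\Si_{0,1}F$ has one more handle than $F$.

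Let $\la$ be a partition with $|\la|$ boxes and $l(\la)$ rows. We denote by $S_\la(F)$ the corresponding Schur functor of $H_1(F;\Q)$, and by $V_\la(F)\subseteq S_\la(F)$ the tensors killed by all contractions with the intersection form. Thus $V_\la(F_{g,1})$ is the irreducible representation of $\Sp_{2g}$ with highest weight $\la$ if $l(\la)\le g$, and is zero otherwise. For such a functor $V$ and an inclusion $F\subseteq S$, put
\[
\Rel^V_n(S,F)=H_n(\G(S),\G(F);V(S),V(F)).
\]
Our main result is the following.

\begin{intro}\label{t:main}
Let $F$ have genus $g$, let $V$ be $S_\la$ or $V_\la$, and let $l=l(\la)$. Then
\begin{align*}
\Rel^V_n(\Si_{1,0}F,F)&=0\quad\text{for } 3n\le 2g-l+1,\\
\Rel^V_n(\Si_{0,1}F,F)&=0\quad\text{for } 3n\le 2g-l.
\end{align*}
If $F$ has at least two boundary circles, then also
\[
\Rel^V_n(\Si_{1,-1}F,F)=0\quad\text{for } 3n\le 2g-l+1.
\]
\end{intro}

In particular $H_n(\G_{g,r};V)$ does not depend on $g$ or on $r\ge1$ once $2g\ge 3n+l+2$. Corollary \ref{c:closed} gives the same range for closed surfaces. Since $V_\la(F_{g+1,1})=0$ for $l>g+1$, we also obtain a range in which $\la$ does not appear:
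\begin{equation}\label{e:uniform}
\Rel_n^{V_\la}(F_{g+1,1},F_{g,1})=0\quad\text{for $3n\le g$ and all $\la$.}
\end{equation}
Neither this bound nor the first bound of Theorem \ref{t:main} can be improved.

\begin{intro}\label{t:sharp}
Suppose $3n=2g-l+2$. Then $\Rel_n^V(F_{g+1,1},F_{g,1})\ne0$ for the exterior power $V=S_{(1^l)}$, and also for $V=V_{(1^l)}$ provided $l\le g+1$.
\end{intro}

Stability is due to Harer \cite{Har} for constant coefficients and to Ivanov \cite{Iva} for coefficient systems of finite degree. The system $V_\la$ has degree $|\la|$. The known ranges for the vanishing of $\Rel_n^{V_\la}(F_{g+1,1},F_{g,1})$ compare with ours as follows.
\begin{center}
\begin{tabular}{ll}
Boldsen \cite[Theorem 1]{Bol} & $3n\le 2g-|\la|$\\
Galatius--Kupers--Randal-Williams \cite{GKRW} & $3n\le 2g-2|\la|+1$\\
Miller--Patzt--Petersen--Randal-Williams \cite{MPPRW} & $4n\le 2g-l+1$\\
Theorem \ref{t:main} & $3n\le 2g-l+1$
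\end{tabular}
\end{center}
The first range uniform in $\la$, of slope $1/4$, was found in \cite{MPPRW}. Its authors observed that the slope is at most $1/3$ and stated the expectation that this bound is sharp; \eqref{e:uniform} confirms it. Unlike Boldsen's theorem, ours is not about arbitrary integral coefficient systems. Remark \ref{r:integral} shows that it fails over $\Z$.

The proof passes through the braid groups. Let $X(m)$ be the reduced Burau representation of $B_{m+1}$ at $t=-1$. It has dimension $m$ and carries an invariant alternating form.

\begin{intro}\label{t:burau}
For $V=S_\la$ or $V_\la$ and $m\ge 1$,
\[
H_n\big(B_{m+1},B_m;V(X(m)),V(X(m-1))\big)=0\quad\text{for }3n<m-l(\la).
\]
\end{intro}

The range in \cite{MPPRW} is $17n<m+1-\max(2,l(\la))$, so the uniform slope for braid groups rises from $1/34$ to $1/6$. Here we do not reach the slope $1/4$ that is expected in \cite{MPPRW}.

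The idea of deducing uniform stability from a comparison with symplectic groups is that of \cite{MPPRW}. We make two changes. First, we compare the symplectic groups with the braid groups only, and then pass to mapping class groups using the disordered arc complex of Harr--Vistrup--Wahl \cite{HVW}. Second, we use algebraic groups in place of arithmetic ones. Borel's vanishing theorem is then replaced by classical invariant theory, and the algebraic arc complex of Sierra--Wahl \cite{SW} by a complex of affine varieties. The required exactness is proved by degenerating these varieties to cones (Proposition \ref{p:exact}).

All our statements can be checked after extending scalars, so from now on the ground field is $\C$.

\tableofcontents

\section{Homology of braid groups and a filtration}

\subsection{The Salvetti complex}

Let $s_1,\dots,s_{m-1}$ be the standard generators of $B_m$. The subgroup $B_a\subseteq B_m$ is generated by $s_1,\dots,s_{a-1}$. In a pair $(B_a,B_{a-1})$, however, the smaller group is always the one generated by $s_2,\dots,s_{a-1}$.

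A permutation $w$ of length $\ell(w)$ has a lift $\tilde w$ to the braid group, given by any reduced word. For $u,v\ge0$ put
\[
\sh_{u,v}=\sum_w(-1)^{\ell(w)}\tilde w\in\C[B_{u+v}],
\]
where $w$ runs over the shortest elements of the cosets $(\mathfrak S_u\times\mathfrak S_v)w$ in $\mathfrak S_{u+v}$. Thus $\sh_{u,0}=\sh_{0,v}=1$, and
\begin{gather}
\sh_{p-1,1}=\sum_{i=1}^p(-1)^{p-i}s_{p-1}s_{p-2}\cdots s_i,\label{e:sh}\\
(\sh_{u,v}\otimes1)\sh_{u+v,w}=(1\otimes\sh_{v,w})\sh_{u,v+w}.\label{e:assoc}
\end{gather}
The last identity holds because both sides are the signed sum over the shortest coset representatives for $\mathfrak S_u\times\mathfrak S_v\times\mathfrak S_w$.

For a sequence $\bc=(c_1,\dots,c_k)$ of positive integers, possibly empty, let $|\bc|=\sum c_i$ and $\deg\bc=|\bc|-k$. We think of $\bc$ as a division of $|\bc|$ strands into consecutive blocks. By \cite{Sal,DS}, the homology of $B_a$ with coefficients in $M$ is computed by the complex
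\[
C(B_a;M)=\bigoplus_{|\bc|=a}M[\bc].
\]
Here $M[\bc]$ is a copy of $M$ in degree $\deg\bc$, and
\[
d(x[\bc])=\sum_i\sum_{\substack{u+v=c_i\\ u,v\ge1}}(-1)^{\deg(c_1,\dots,c_{i-1})+u}(\sh_{u,v}x)[c_1,\dots,c_{i-1},u,v,c_{i+1},\dots,c_k],
\]
with $\sh_{u,v}$ acting on the strands of the $i$th block. For a $B_{a-1}$-submodule $M'\subseteq M$, the map $C(B_{a-1};M')\to C(B_a;M)$ is $x[\bc]\mapsto x[1,\bc]$. We denote its mapping cone by $C(B_a,B_{a-1};M,M')$. When the coefficients are chain complexes we take total complexes.

\subsection{Towers of groups}

\begin{defn}
A \emph{tower of height $m$} is a sequence of groups $G_0\subseteq\dots\subseteq G_m$ with a homomorphism $B_m\to G_m$, such that $s_i$ centralizes $G_j$ for $i<m-j$ and lies in $G_j$ for $i>m-j$.
\end{defn}

If $E$ is a $G_m$-module, the coinvariants $E_{G_j}$ form a $B_{m-j}$-module. For $0\le j\le m$ we define a complex $K^j(E)$ by
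\[
K^j_p(E)=E_{G_{j-p}},\qquad 0\le p\le j.
\]
The differential on $K^j_p(E)$ is $(-1)^p\sh_{p-1,1}$, acting on the strands $m-j+1,\dots,m-j+p$, followed by the projection to $E_{G_{j-p+1}}$. By \eqref{e:assoc} its square is $\pm(1-s_{m-j+p-1})\sh_{p-2,2}$, which is zero in $E_{G_{j-p+2}}$. The complex $K^j(E)$ depends only on the $G_j$-module $E$, and $B_{m-j}$ acts on it. It is a form of the $\mathcal K$-complex of \cite{EVW}.

\begin{prop}\label{p:filtration}
Let $E$ be a bounded below complex of $G_m$-modules, $m\ge1$, and let $E'$ be a subcomplex of $G_{m-1}$-modules. The cone of $E'_{G_{m-1}}\to E_{G_m}$ is quasi-isomorphic to a complex $T$ with a filtration $T=T^0\supseteq\dots\supseteq T^m\supseteq T^{m+1}=0$ such that $T^0/T^1=K^m(E)$ and
\[
T^a/T^{a+1}=C\big(B_a,B_{a-1};K^{m-a}(E),K^{m-a}(E')\big),\qquad 1\le a\le m.
\]
\end{prop}

\begin{proof}
The construction is natural and all filtrations are finite, so we may describe it for modules. Put
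\[
T(E)=\bigoplus_{|\bc|+p+j=m}E_{G_j}[\bc;p],\qquad p,j\ge0,
\]
with $[\bc;p]$ in degree $\deg\bc+p$. Its differential is $d_1+d_2+d_3$, where $d_1$ is the Salvetti differential on $\bc$ and
\begin{align*}
d_2(x[\bc;p])&=(-1)^{\deg\bc}\sum_{i=1}^p(\sh_{i,p-i}x)[\bc,i;p-i],\\
d_3(x[\bc;p])&=(-1)^{\deg\bc+p}(\sh_{p-1,1}x)[\bc;p-1].
\end{align*}
The shuffles act on the $p$ strands following $\bc$, and $d_3$ includes the projection to $E_{G_{j+1}}$. Both maps are zero for $p=0$. We know that $d_1^2=d_3^2=0$, and $d_1d_3+d_3d_1=0$ because the two maps act on disjoint strands. The identities $d_2d_3+d_3d_2=0$ and $d_1d_2+d_2d_1+d_2^2=0$ follow from \eqref{e:assoc}.

Filter $T(E)$ by $j$, which is raised only by $d_3$. In the quotient belonging to some $j<m$, the terms with $p=0$ form a subcomplex. The component $x[\bc;p]\mapsto\pm x[\bc,p;0]$ of $d_2$ maps the other terms isomorphically onto it, so this quotient is acyclic. Hence the inclusion of $E_{G_m}[\emptyset;0]$ in $T(E)$ is a quasi-isomorphism. It has a left inverse $\varepsilon\colon T(E)\to E_{G_m}$, given by the projections on the terms $[1,\dots,1;0]$. This is a chain map because every $s_i$ acts trivially on $E_{G_m}$, and because the terms $d_2$ and $d_3$ of the boundary of $x[1,\dots,1;1]$ cancel under $\varepsilon$.

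The groups $G_0,\dots,G_{m-1}$, with $s_2,\dots,s_{m-1}$, form a tower of height $m-1$, so $T(E')$ is defined. The chain map $T(E')\to T(E)$, $x[\bc;p]\mapsto x[1,\bc;p]$, commutes with $\varepsilon$. Let $T$ be its cone. Let $T^a$ consist of the terms of $T(E)$ with $|\bc|\ge a$ and those of $T(E')$ with $|\bc|\ge a-1$. Since $d_2$ raises $|\bc|$ while $d_1$ and $d_3$ preserve it, the quotients are as stated.
\end{proof}

The complex $T(E)$ is a twisted tensor product built on the cobar description of braid homology in \cite{ETW}. Filtrations of such cobar complexes are also used by Ma \cite{Ma}, for Hurwitz spaces of finite racks.

\section{Formed spaces and algebraic arcs}

\subsection{The coefficients}

A \emph{formed space} is a finite-dimensional vector space $X$ with an alternating form $\om$, possibly degenerate. Morphisms are linear maps that preserve $\om$.

\begin{defn}
Fix $l\ge0$ and a set $I$ of pairs in $\{1,\dots,l\}$. Let $P(X)\subseteq\Sym(X)^{\otimes l}$ be the graded dual of
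\[
A(X)=\C[X^l]\big/\big(\om(x_i,x_k):\{i,k\}\in I\big).
\]
We call $P$ a \emph{functor of width $l$}.
\end{defn}

We shall use three properties of these functors.
\begin{itemize}
\item[(P1)] $S_\la$ and $V_\la$ are natural direct summands of functors of width $l(\la)$.
\item[(P2)] $X\otimes P(X)$ is a natural direct summand of a functor of width $l+1$.
\item[(P3)] If $X=X_1\oplus\C z$ with $z$ in the radical, then $P(X)=P(X_1)\otimes\Sym(\C z)^{\otimes l}$. The descending filtration by the degree in $z$ is independent of $X_1$, and its quotients are sums of copies of $P(X/\C z)$.
\end{itemize}
For (P1), the Cauchy formula gives $P(X)=\bigoplus_\la S_\la(X)\otimes S_\la(\C^l)$ when $I$ is empty. When $I$ contains all pairs, $P(X)$ consists of the traceless tensors in this sum, so it equals $\bigoplus_\la V_\la(X)\otimes S_\la(\C^l)$. For (P2), add a variable $x_{l+1}$ and take the part of degree one in it. Property (P3) holds because the relations do not involve the $z$-coordinates.

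By (P1) it suffices to prove Theorems \ref{t:main} and \ref{t:burau} for functors of width $l$.

\subsection{Marked spaces}

\begin{defn}
An \emph{$m$-marking} of a formed space is a decomposition $X=\C e_1\oplus\dots\oplus\C e_m\oplus X_0$ such that $\om(e_i,e_k)=1$ for $i<k$, and $\om(e_i,x)$ is independent of $i$ for $x\in X_0$. We then write $X'=\C e_2\oplus\dots\oplus\C e_m\oplus X_0$.
\end{defn}

The braid group $B_m$ acts on $X$ by the transvections
\begin{equation}\label{e:transv}
s_i(x)=x+\om(e_i-e_{i+1},x)(e_i-e_{i+1}).
\end{equation}
Note that $s_ie_{i+1}=e_i$, and that $s_i$ fixes $X_0$ and the $e_k$ with $k\neq i,i+1$. For $1\le a\le m$ we can regard $X$ as $a$-marked, by absorbing $e_{a+1},\dots,e_m$ into $X_0$. This does not change $X'$.

Let $Y_j$ be the span of $e_{m-j+1},\dots,e_m$, and let $\dd\colon Y_j\to\C$ take the value $1$ on these vectors. The triples $(Y_j,\om,\dd)$ are the basic formed spaces with boundary of \cite{SW}. Let $Q_j$ be the automorphism group of $(Y_j,\om,\dd)$, acting trivially on $X_0$ and on the other $e_i$. It preserves $\om$ on $X$, and $Q_0\subseteq\dots\subseteq Q_m$ is a tower with $Q_0=Q_1=1$.

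Let $z=e_{m-j+1}-e_{m-j+2}+\cdots\pm e_m\in Y_j$. There are two cases.
\begin{itemize}
\item If $j$ is odd, then $z$ spans the radical of $Y_j$ and $\dd z=1$. We put $U_j=\ker\dd$.
\item If $j$ is even, then $Y_j$ is non-degenerate and $\dd=\om(z,-)$. We put $U_j=Y_j$.
\end{itemize}
In both cases the reductive group $R_j=\Sp(U_j)$ acts on $X=U_j\oplus U_j^\perp$. The group $Q_j$ equals $R_j$ if $j$ is odd, and is the stabilizer of $z$ in $R_j$ if $j$ is even. The action of $R_j$ commutes with $B_{m-j}$, and it preserves $X'$ when $j<m$.

\begin{lem}\label{l:coinv}
If $P$ has width $l<m$, then $P(X')_{Q_{m-1}}\to P(X)_{Q_m}$ is an isomorphism.
\end{lem}

\begin{proof}
We prove the dual statement, that $A(X)^{Q_m}\to A(X')^{Q_{m-1}}$ is an isomorphism. The functor of $Q_j$-invariants is exact on algebraic $R_j$-modules, since these are semisimple. The relations defining $A$ are $R_j$-invariant. So $A(X)^{Q_m}$ is the quotient of $\C[X^l]^{Q_m}$ by the ideal that these relations generate, and likewise for $X'$. We may therefore assume $I=\emptyset$, and then also $X_0=0$.

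It now suffices to show that for $j\ge l$ the ring $\C[Y_j^l]^{Q_j}$ is the polynomial ring on the functions $\dd x_i$ and $\om(x_i,x_k)$, $i<k$. The fundamental theorems of invariant theory \cite{GW} say that the $\Sp_{2g}$-invariants of $q$ vectors are generated by their pairings, and that these are algebraically independent if $q\le 2g+1$. For $j=2g+1$ the claim follows from $Y_j=U_j\oplus\C z$. For $j=2g>0$ the orbit of $z$ is $U_j\setminus0$, whose complement has codimension at least two. Hence $\C[Y_j^l]^{Q_j}=\C[U_j^{l+1}]^{R_j}$, and $l+1\le 2g+1$. The case $j=0$ is trivial.
\end{proof}

\subsection{Exactness of the algebraic arc complex}

In this subsection the complexes $K^j$ are formed with the tower $Q_0\subseteq\dots\subseteq Q_m$.

\begin{prop}\label{p:exact}
Let $j\ge1$ and let $E$ be a direct sum of algebraic representations of $R_j$. Then $H_p(K^j(E))=0$ for $3p<j+3$.
\end{prop}

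\begin{proof}
We may assume that $m=j$ and that $E$ is finite-dimensional. For $j=1$ the complex is an isomorphism $E\to E$. Let $j\ge2$, and write $R=R_j$, $U=U_j$ and $\dim U=2g$.

\emph{The dual complex.} The form $b(x,y)=\om(x,y)+\dd x\,\dd y$ is upper unitriangular in the basis $e_i$. Hence $Y_{j-p}$ is the set of $y$ with $b(y,e_i)=0$ for $i\le p$. It follows that $Q_{j-p}$ is the pointwise stabilizer of $e_1,\dots,e_p$ in $Q_j$.

For $j$ odd let $h_i=e_i-z\in U$, and let $O_p$ be the $R$-orbit of $(h_1,\dots,h_p)$. For $j$ even let $h_0=z$ and $h_i=e_i$, and let $O_p$ be the $R$-orbit of $(h_0,\dots,h_p)$. In both cases $O_p=R/Q_{j-p}$, so
\[
K^j_p(E)^*=\Hom_R(E,\C[O_p]).
\]
The element $(s_{p-1}\cdots s_i)^{-1}$ carries $(e_1,\dots,e_{p-1})$ to $(e_1,\dots,\widehat{e_i},\dots,e_p)$. By \eqref{e:sh}, the differential is therefore induced by the alternating sum of the maps $O_p\to O_{p-1}$ that omit the entry with index $i$, for $1\le i\le p$. As $R$ is reductive, it is enough to study the exactness of $\C[O_\bullet]$.

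\emph{Equations for the orbits.} Let $q$ be the number of vectors in a point of $O_p$, so $q=p$ or $p+1$. Let $N_q\subseteq U^q$ be the subscheme defined by $\om(h_i,h_k)=1$ for $i<k$. We claim that $\C[O_p]=\C[N_q]$ when $q\le2g$.

By Witt's theorem, $O_p$ is the open subset of linearly independent tuples in $N_q$. There $N_q$ is smooth of dimension $2gq-\binom q2$. A linear relation among the $h_i$ lies in the kernel of their Gram matrix. So there is none for $q$ even, and for $q$ odd it must be $\sum(-1)^ih_i=0$. In the second case the dependent tuples inject into $N_{q-1}$, so they have codimension at least $2g-q+1\ge2$. Thus $N_q$ is a complete intersection that is regular in codimension one. It is therefore normal, and the claim follows.

\emph{Degeneration.} Let $Z_q\subseteq U^q$ be the subscheme defined by $\om(h_i,h_k)=0$, the Littlewood variety of \cite{SSW}. The tuples in $Z_q$ spanning a subspace of dimension $k\le\min(g,q)$ form a set of dimension $2gk-\binom k2+k(q-k)$. This is less than $2gq-\binom q2$ by
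\[
\tfrac12(q-k)(4g-3k-q+1),
\]
which is non-negative when $q\le g+1$. For such $q$ the quadrics $\om(h_i,h_k)$ form a regular sequence. They are the leading terms of the equations of $N_q$, so the filtration by degree has
\[
\operatorname{gr}\C[N_q]=\C[Z_q]\qquad (q\le g+1).
\]
Omitting an entry is a linear map, so these identifications respect the differentials. The complex $\C[Z_\bullet]$ is exact: the map $Z_q\to Z_{q+1}$ that appends the zero vector gives a contracting homotopy. Since $g+1\le 2g$, we conclude that $\C[O_\bullet]$ is exact at $O_p$ whenever $q+1\le g+1$.

We have shown that $H_p(K^j(E))=0$ for $p\le g$ if $j=2g+1$, and for $p\le g-1$ if $j=2g$. The only remaining pairs with $3p<j+3$ are $(j,p)=(2,1)$ and $(4,2)$. The first asks that $E_{Q_2}=E/(1-s_1)E$. This holds because $s_1$ generates a Zariski dense subgroup of $Q_2\cong\C$. The second is the next lemma.
\end{proof}

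\begin{lem}
If $E$ is an algebraic representation of $R_4=\Sp_4$, then $H_2(K^4(E))=0$.
\end{lem}

\begin{proof}
We work in the dual complex. Let $\xi\in E^*$ satisfy $\xi s_3=\xi$ and $\xi(1-s_2+s_2s_1)=0$. We must write $\xi=\eta(1-s_1)$ with $\eta$ invariant under $s_2$ and $s_3$. This suffices because $s_2$ and $s_3$ generate a Zariski dense subgroup of $Q_3=\mathrm{SL}_2$.

On $\tilde E=E\oplus\C$ put
\[
\tilde s_1(x,t)=(s_1x,t+\xi x),\qquad \tilde s_i(x,t)=(s_ix,t)\quad(i=2,3).
\]
The conditions on $\xi$ are exactly the braid relations for the $\tilde s_i$. An equivariant retraction $\tilde E\to\C$ has the form $(x,t)\mapsto t+\eta x$ with $\eta$ as required. So we have to split the extension $0\to\C\to\tilde E\to E\to0$.

The Lie algebra of $Q_4$ is $\mathfrak q=\mathfrak{sl}_2\ltimes\mathfrak n$, with $\mathfrak n$ the three-dimensional Heisenberg algebra. It is generated by the three elements $\log s_i$. Let $\mathfrak l\subseteq\mathfrak{gl}(\tilde E)\times\mathfrak q$ be the Lie algebra generated by the $L_i=(\log\tilde s_i,\log s_i)$. We have
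\[
[L_1,L_3]=0,\qquad [L_i,[L_i,L_k]]=2L_i\quad\text{for }|i-k|=1.
\]
For $\{i,k\}=\{2,3\}$ the second relation follows from \eqref{e:transv}, since $\tilde E$ is a direct sum under $s_2$ and $s_3$. Conjugation by $s_1s_2s_3$ then gives it for $\{1,2\}$.

We claim that $\dim\mathfrak l\le6$; compare \cite{CSUW}. The elements $\se=L_3$, $\sF=-L_2$ and $\sH=[\se,\sF]$ form an $\mathfrak{sl}_2$-triple. The element $L_1-\se$ is killed by $\operatorname{ad}\se$ and by $(\operatorname{ad}\sF)^2$. Hence $L_1=\se+u+c$, where $u$ and $c$ are highest weight vectors of weights $1$ and $0$. Put $v=[\sF,u]$. Then $[L_1,\sF]=\sH-v$, and
\[
-2(\se+u+c)=[L_1,[L_1,\sF]]=-2\se-2u-[u,v]-[c,v].
\]
Comparing weights gives $[u,v]=2c$ and $[c,v]=0$. Then also $[c,u]=[c,[\se,v]]=0$. So $\se,\sF,\sH,u,v,c$ span a Lie algebra, which proves the claim.

It follows that $\mathfrak l\to\mathfrak q$ is an isomorphism. Thus $\tilde E$ is an extension of $\mathfrak q$-modules, and it is classified by an element of
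\[
H^1(\mathfrak q;E^*)=H^1(\mathfrak n;E^*)^{\mathfrak{sl}_2}.
\]
The algebra $\mathfrak n$ is the nilradical of the parabolic subalgebra of $\mathfrak{sp}_4$ that stabilizes a line. By Kostant's theorem \cite{Kos}, $H^1(\mathfrak n;V_{(\mu_1,\mu_2)})$ is the irreducible module of highest weight $(\mu_2-1,\mu_1+1)$ for the Levi factor $\mathfrak{gl}_1\times\mathfrak{sl}_2$. It has no $\mathfrak{sl}_2$-invariants, as $\mu_1+1>0$. So the extension splits over $\mathfrak q$, and hence over $B_4$.
\end{proof}

\section{Homology stability of the braid group}

\begin{thm}\label{t:braid}
Let $X$ be an $m$-marked formed space, $m\ge1$, and let $P$ have width $l$. Then
\[
H_n(B_m,B_{m-1};P(X),P(X'))=0\quad\text{for }3n<m-l.
\]
\end{thm}

\begin{proof}
We use induction on $m$. There is nothing to prove unless $m>l$. Apply Proposition \ref{p:filtration} to the tower $(Q_j)$ with $E=P(X)$ and $E'=P(X')$. The complex $T$ is acyclic by Lemma \ref{l:coinv}, and $T^m=C(B_m,B_{m-1};P(X),P(X'))$. So the group we want is $H_{n+1}(T/T^m)$. It suffices to show that $H_k(T^a/T^{a+1})=0$ for $a<m$ and $3k<m-l+3$.

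For $a=0$ this follows from Proposition \ref{p:exact}. Let $1\le a<m$ and $j=m-a$. Since $R_j$ commutes with $B_a$ and preserves $X'$,
\[
D=C(B_a,B_{a-1};P(X),P(X'))
\]
is a complex of semisimple $R_j$-modules, and $T^a/T^{a+1}=K^j(D)$. By semisimplicity, $D$ is equivariantly homotopy equivalent to its homology. Hence
\[
H_k(T^a/T^{a+1})\cong\bigoplus_{p+q=k}H_p\big(K^j(H_qD)\big).
\]
A non-zero summand has $3q\ge a-l$, by the inductive hypothesis for $X$ with its $a$-marking. It also has $3p\ge j+3$, by Proposition \ref{p:exact}. So $3k\ge m-l+3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:burau}]
The space $X=X(m)$ is the kernel of $\dd$ on $Y_{m+1}$. It is $m$-marked by the vectors $e_i-e_{m+1}$, with $X_0=0$ and $X'=X(m-1)$. Filter $C(B_{m+1},B_m;P(X),P(X'))$ by the size $j+1$ of the last block. For $j<m$ the quotient is $C(B_{m-j},B_{m-j-1};P(X),P(X'))$, shifted up by $j$. For $j=m$ it is $P(X)$ in degree $m$. By Theorem \ref{t:braid}, homology in degree $n$ can occur only if $3(n-j)\ge m-j-l$ for some $j\ge0$. This forces $3n\ge m-l$.
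\end{proof}

\section{Homology stability of the mapping class group}

For a surface $F$ we write $P(F)$ for the value of $P$ on $H_1(F)$ with its intersection form. The sign of this form does not affect $P(F)$.

\subsection{The disordered arc complex}

Choose distinct points $b_0,b_1\in\dd F$. Let $\nu\in\{1,2\}$ be the number of boundary circles that they occupy, and put
\[
m(F)=2\operatorname{genus}(F)+\nu-1.
\]
A simplex of the \emph{disordered arc complex} $\mathcal D(F)$ is an isotopy class of systems of arcs from $b_0$ to $b_1$ with the following properties: the arcs are disjoint away from their ends, their complement is connected, and they have the same anticlockwise order at $b_0$ and at $b_1$.

\begin{thm}[{\cite[Theorem C]{HVW}}]\label{t:HVW}
The complex $\mathcal D(F)$ is $\frac{m(F)-4}{3}$-connected.
\end{thm}

We recall some elementary facts about this complex, from \cite[\S2, Proposition 3.2]{Bol} and \cite[\S\S2--4]{HVW}. Cut $F$ along the first arc of a simplex, and keep the copies of $b_0$ and $b_1$ next to the remaining arcs. This changes $\nu$ to $3-\nu$ and lowers $m(F)$ by one. The inclusion of the cut surface in $F$ is $\Si_{0,1}$ if $\nu=2$ and $\Si_{1,-1}$ if $\nu=1$, and all maps $\Si_{0,1}$ and $\Si_{1,-1}$ arise in this way. The maximal number of arcs in a simplex is $m=m(F)$. The group $\G(F)$ acts transitively on the simplices of each dimension, and the stabilizer of a simplex is the mapping class group of the cut surface.

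Fix a simplex $(\al_1,\dots,\al_m)$. Let $F_j$ be the result of cutting along $\al_1,\dots,\al_{m-j}$, so that $m(F_j)=j$, and put $G_j=\G(F_j)$. The curves obtained by pushing $\al_i\cup\al_{i+1}$ into the interior form a chain. Let $s_i$ be the Dehn twist along the $i$th curve, in the direction for which $s_i\al_{i+1}=\al_i$. It fixes $F_0$ and the arcs $\al_k$ with $k\ne i,i+1$. The $i$th curve lies in $F_j$ for $i>m-j$ and is disjoint from $F_j$ for $i<m-j$. Thus $G_0\subseteq\dots\subseteq G_m$ is a tower.

Let $W^j$ be the augmented chain complex of $\mathcal D(F_j)$, with the simplices of $p$ arcs placed in degree $p$. Then $W^j_p=\C[G_j/G_{j-p}]$. The face maps are computed from $s_i\al_{i+1}=\al_i$, exactly as for the orbits $O_p$ above. So for this tower
\begin{equation}\label{e:W}
K^j(E)=(W^j\otimes E)_{G_j},\qquad\text{and}\qquad H_p(W^j)=0\text{ for }3p<j,
\end{equation}
where the second statement is Theorem \ref{t:HVW}.

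Finally, close up each $\al_i$ by one fixed arc in $F_0$, to get a class $e_i\in H_1(F)$. The loop so obtained passes once through the strip removed in cutting along $\al_i$. Hence
\[
H_1(F_j)=\C e_{m-j+1}\oplus\dots\oplus\C e_m\oplus H_1(F_0).
\]
For a suitable sign of the intersection form, $s_i$ acts by \eqref{e:transv}. From $s_ie_{i+1}=e_i$ we get $\om(e_i,e_{i+1})=1$. Since $s_i$ fixes $H_1(F_0)$ and the $e_k$ with $k\ne i,i+1$, the class $e_i-e_{i+1}$ is orthogonal to all of these. Therefore $X=H_1(F)$ is $m$-marked, with $X'=H_1(F_{m-1})$.

\subsection{Attaching a pair of pants}

\begin{thm}\label{t:pants}
Let $m=m(F)\ge1$ and let $P$ have width $l$. Then $\Rel^P_n(F_m,F_{m-1})=0$ for $3n<m-l$.
\end{thm}

\begin{proof}
Let $\Phi$ be a free resolution of $\C$ over $G_m$. Apply Proposition \ref{p:filtration} to $E=\Phi\otimes P(X)$ and $E'=\Phi\otimes P(X')$. Then $H_n(T)=\Rel^P_n(F_m,F_{m-1})$. By \eqref{e:W}, with $j=m-a$, we have
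\[
T^a/T^{a+1}=(W^j\otimes D)_{G_j},
\]
where $D=E$ if $a=0$ and $D=C(B_a,B_{a-1};E,E')$ if $a\ge1$.

In both cases $D$ is a complex of free $G_j$-modules in non-negative degrees, and $H_q(D)=0$ for $3q<a-l$. For $a=0$ this condition is empty. For $a\ge1$ it is Theorem \ref{t:braid}, because $D$ is quasi-isomorphic to $C(B_a,B_{a-1};P(X),P(X'))$. Together with \eqref{e:W}, this shows that $W^j\otimes D$ has no homology in degrees $n$ with $3n<j+a-l=m-l$. It is a bounded below complex of free $G_j$-modules, so the same is true of its coinvariants.
\end{proof}

If the smaller surface has genus $g$, then $m=2g+1$ for $\Si_{0,1}$ and $m=2g+2$ for $\Si_{1,-1}$. This proves the second and third statements of Theorem \ref{t:main}.

\subsection{Attaching a handle}

Composing the two maps gives the first statement of Theorem \ref{t:main} only for $3n\le 2g-l$. The remaining degree needs another argument. For constant coefficients it was obtained in \cite{GKRW} by a different method.

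Write $C(F;M)$ for the bar complex of $\G(F)$ with coefficients in $M$, and put $C(F)=C(F;P(F))$. For $\beta\in\G(F)$, let $h_\beta$ be the standard chain homotopy between the identity of $C(F)$ and conjugation by $\beta$. Consider a subgroup centralized by $\beta$, with coefficients fixed by $\beta$. On its chains, $h_\beta$ is up to sign the cross product with the $1$-cycle $[\beta]$.

\begin{thm}
Let $F$ have genus $g$ and let $P$ have width $l$. Then $\Rel_n^P(\Si_{1,0}F,F)=0$ for $3n\le 2g-l+1$.
\end{thm}

\begin{proof}
We use induction on $n$, for all $F$ and $P$ at once. Write $S=\Si_{1,0}F$ as a boundary connected sum $F\natural J$, with $J$ a one-holed torus. Let $F^+=F\natural A$, where $A\subseteq J$ is an annulus around a non-separating curve $z$. Then $F^+=\Si_{0,1}F$ and $S=\Si_{1,-1}F^+$.

Capping off the boundary circle $z$ of $F^+$ gives a left inverse to $C(F)\to C(F^+)$. By Theorem \ref{t:pants}, the map $C(F^+)\to C(S)$ is injective on $H_{n-1}$ and surjective on $H_n$. It therefore suffices to prove that
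\begin{equation}\label{e:goal}
H_n(C(F^+))\longrightarrow\Rel^P_n(S,F)\quad\text{is zero.}
\end{equation}

If $n\ge1$ then $g\ge1$. In that case we write $F=\bar F\natural J'$, where $J'$ is a one-holed torus attached to the same boundary circle as $J$. We put $\bar F^+=\bar F\natural A$ and $\bar S=\bar F\natural J$.

\emph{Step 1.} Let $\Theta(F)$ be the cone of $C(F;P(F^+))\to C(F^+)$. We show that the map in \eqref{e:goal} factors through $H_n\Theta(F)$, compatibly with the inclusion $\bar F\subseteq F$.

By (P3) we have $P(F^+)=P(F)\oplus N$ as $\G(F)$-modules, where $N$ is the part of positive degree in $z$. The Lie algebra $\mathfrak{sl}_2=\mathfrak{sp}(H_1(J))$ acts on $P(S)$ and commutes with $\G(F)$. Choose an $\mathfrak{sl}_2$-triple such that the Dehn twist $t$ along $z$ acts as $\exp\se$. An element $x\in N$ of degree $k$ in $z$ is a highest weight vector of weight $k$. Put $\psi(x)=\sF x/k$. Then $\psi\colon N\to P(S)$ is $\G(F)$-equivariant, and $(t-1)\psi(x)=x$.

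Since $t$ centralizes $\G(F)$, the composite $h_t\psi$ is, up to sign, a null-homotopy of $C(F;N)\to C(S)$. It extends the map $C(F^+)\to C(S)/C(F)$ to a chain map $\Theta(F)\to C(S)/C(F)$. The same formula works for $\bar F$, and gives a commutative square
\[
\begin{array}{ccc}
H_n\Theta(\bar F)&\longrightarrow&H_n\Theta(F)\\
\downarrow&&\downarrow\\
\Rel^P_n(\bar S,\bar F)&\longrightarrow&\Rel^P_n(S,F).
\end{array}
\]
As $H_0\Theta(F)=0$, the case $n=0$ is done. For $n\ge1$ we show that the upper map is surjective and that the lower map is zero.

\emph{Step 2.} We show that the cone of $\Theta(\bar F)\to\Theta(F)$ has no homology in degree $n$. The filtration in (P3) is finite in each polynomial degree. So we may replace the coefficients $P(F^+)$ and $P(\bar F^+)$ by $P(F)$ and $P(\bar F)$, pulled back along the capping maps.

Let $UF\simeq F\times S^1$ be the unit tangent bundle. The Birman sequence
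\[
1\to\pi_1(UF)\to\G(F^+)\to\G(F)\to1
\]
is split by $\Si_{0,1}$ and is natural for $\bar F\subseteq F$. Its relative Hochschild--Serre spectral sequence has
\[
E^2_{p,q}=H_p\big(\G(F),\G(\bar F);H_q(UF)\otimes P(F),H_q(U\bar F)\otimes P(\bar F)\big).
\]
The row $q=0$ is split off by the section, and the rows $q=1,2$ converge to the homology of our cone. The module $H_1(UF)$ is a natural extension of $H_1(F)$ by $\C$, and $H_2(UF)\cong H_1(F)$. By (P2), the coefficients in these two rows are built from summands of functors of width at most $l+1$. Our assumption on $n$ is equivalent to
\[
3(n-1)\le 2(g-1)-(l+1)+1.
\]
So $E^2_{n-1,1}$ and $E^2_{n-2,2}$ vanish by induction.

\emph{Step 3.} This step is a standard conjugation argument, cf.\ \cite{RW,GKRW}. Push $\bar F$ away from the boundary circle of $S$ where the handles are attached. Its complement is then a copy of $F_{2,2}$. Each of $\bar S$ and $F$ is the union of $\bar F$ and a copy of $F_{1,2}$ in this complement. By the classification of surfaces, some $\beta\in\G_{2,2}$ carries $\bar S$ to $F$. The group $\G_{2,2}$ centralizes $\G(\bar F)$ and acts trivially on $P(\bar F)$.

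Let $c\in C_n(\bar S)$ have $dc\in C_{n-1}(\bar F)$. The conjugate of $c$ by $\beta$ lies in $C_n(F)$. So modulo $C_n(F)$ and boundaries,
\[
c\equiv\pm h_\beta(dc)=\pm[\beta]\times dc.
\]
This is a boundary, because $H_1(\G_{2,2};\C)=0$ \cite[Theorem 5.1]{Kor}. Hence the lower map is zero, and \eqref{e:goal} follows.
\end{proof}

This completes the proof of Theorem \ref{t:main}.

\subsection{Closed surfaces}

Let $\G_g$ be the mapping class group of the closed surface of genus $g$. Its stable cohomology with coefficients in $V_\la$ was computed by Looijenga \cite{Loo}.

\begin{cor}\label{c:closed}
The dimension of $H^n(\G_g;V_\la)$ is independent of $g\ge2$ in the range $2g\ge3n+l(\la)+2$.
\end{cor}

\begin{proof}
Let $\G_g^*$ be the group with one marked point. Write $b^n(\la)$, $p^n(\la)$ and $c^n(\la)$ for the dimension of $H^n(-;V_\la)$ on $\G_{g,1}$, $\G_g^*$ and $\G_g$ respectively.

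For large $g$, the cohomology of $\G_{g,1}$ with coefficients in tensor powers of $H_1$ is spanned by products of twisted Miller--Morita--Mumford classes \cite{Kaw}, \cite[\S3]{KRW}. These classes are compatible with stabilization and are defined on $\G_g^*$. By Theorem \ref{t:main}, their images span $H^n(\G_{g,1};V_\la)$ throughout our range. So restriction from $\G_g^*$ is surjective in this range, and the Gysin sequence gives
\[
p^n(\la)=b^n(\la)+p^{n-2}(\la).
\]
Hence $p^n(\la)$ is independent of $g$ in the range.

The Leray spectral sequence of the universal curve degenerates. For $g\ge l(\la)$ it gives
\[
p^n(\la)=c^n(\la)+c^{n-2}(\la)+\sum_\mu c^{n-1}(\mu),
\]
where $\mu$ runs over the partitions obtained from $\la$ by adding or removing a box. Since $l(\mu)\le l(\la)+1$, induction on $n$ shows that $c^n(\la)$ is constant for $g\ge l(\la)$ in the range. If the range contains some $g<l(\la)$, then $p^n(\la)=0$ for that $g$. In that case $p^n(\la)$, and hence $c^n(\la)$, vanishes throughout the range.
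\end{proof}

\section{Sharpness}

We use powers of the extended Johnson homomorphism, as Morita did for constant coefficients \cite{Mor}.

\begin{proof}[Proof of Theorem \ref{t:sharp}]
We write $g$ for the larger of the two genera, so that $3n+l=2g$. Put $H_g=H_1(F_{g,1})$. The central element $-1\in\Sp_{2g}(\Z)$ acts on $\Lambda^3H_g$ by $-1$, so all cohomology of $\Sp_{2g}(\Z)$ with these coefficients vanishes. Hence the Johnson homomorphism \cite{Joh} is the restriction to the Torelli group of a unique class
\[
k_g\in H^1(\G_{g,1};\Lambda^3H_g).
\]
For the same reason, $k_{a+b}$ restricts to $k_a+k_b$ on $\G_{a,1}\times\G_{b,1}$. Pairing with $k_g^n\in H^n(\G_{g,1};\Lambda^{3n}H_g)$ defines
\[
\varphi_{g,n,l}\colon H_n(\G_{g,1};\Lambda^lH_g)\longrightarrow\Lambda^{2g}H_g=\C.
\]
This map vanishes on the image of $H_n(\G_{g-1,1};\Lambda^lH_{g-1})$, because $\Lambda^{2g}H_{g-1}=0$. So the theorem for exterior powers follows once we know that $\varphi_{g,n,l}\ne0$.

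The classes $k_a$ and $k_b$ commute, since both their degree and their exterior degree are odd. By the binomial theorem, the value of $\varphi$ on a cross product is the product of its values on the factors, up to sign and a binomial coefficient. Every triple $(g,n,l)$ with $3n+l=2g$ is a sum of copies of
\[
(1,0,2),\qquad(2,1,1),\qquad(3,2,0).
\]
So it suffices to treat these three. The first is clear. The second holds because the Johnson homomorphism is non-zero in genus two.

For the third we use that $k_3$ is a non-zero multiple of the twisted Miller--Morita--Mumford class $m_{0,3}\in H^1(\G_{3,1};H_3^{\otimes3})$ \cite{KM}. Up to a non-zero scalar, the map $H_3^{\otimes 6}\to\Lambda^6H_3=\C$ is the Pfaffian, a signed sum of the $15$ ways of contracting six factors in pairs. Each way defines a connected trivalent graph with two vertices. By the contraction formula (\cite{KM}, \cite[Proposition 3.10]{KRW}), each therefore takes $m_{0,3}\cdot m_{0,3}$ to $\pm\kappa_1$ in $H^2(\G_{3,1};\C)$. Since $15$ is odd, $k_3^2$ is a non-zero multiple of $\kappa_1$. Finally, $\kappa_1\ne0$ in genus three; see \cite[\S1]{GKRW}.

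It remains to consider $V_{(1^l)}$ for $l\le g$. For $l\le1$ it equals $\Lambda^l$. For $2\le l\le g$, contraction gives exact sequences
\[
0\to V_{(1^l)}\to\Lambda^lH\to\Lambda^{l-2}H\to0
\]
for both $H=H_g$ and $H=H_{g-1}$. By Theorem \ref{t:main}, the relative group in degree $n$ vanishes for $\Lambda^{l-2}$. So the relative group for $V_{(1^l)}$ surjects onto the one for $\Lambda^l$, which is non-zero.
\end{proof}

\begin{rem}\label{r:integral}
Theorem \ref{t:main} does not hold over $\Z$, even for one row and $n=0$. Let $V(F)$ be the lattice of symmetric tensors in $H_1(F;\Z)^{\otimes k}$, with $k=4^g-1$ and $g\ge1$. The product of all non-zero linear forms on $H_1(F_{g,1};\mathbb F_2)$ defines a non-zero invariant homomorphism $V(F_{g,1})\to\mathbb F_2$. It vanishes on $V(F_{g-1,1})$, so $\Rel_0^V(F_{g,1},F_{g-1,1})\ne0$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{Bol} S. K. Boldsen, \emph{Improved homological stability for the mapping class group with integral or twisted coefficients}, Math. Z. 270 (2012), 297--329. Numbering refers to the arXiv version of April 2009.

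\bibitem{CSUW} A. M. Cohen, A. Steinbach, R. Ushirobira and D. Wales, \emph{Lie algebras generated by extremal elements}, J. Algebra 236 (2001), 122--154.

\bibitem{DS} C. De Concini and M. Salvetti, \emph{Cohomology of Artin groups}, Math. Res. Lett. 3 (1996), 293--297.

\bibitem{ETW} J. S. Ellenberg, T. Tran and C. Westerland, \emph{Fox--Neuwirth--Fuks cells, quantum shuffle algebras, and Malle's conjecture for function fields}, arXiv:1701.04541.

\bibitem{EVW} J. S. Ellenberg, A. Venkatesh and C. Westerland, \emph{Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields}, Ann. of Math. 183 (2016), 729--786.

\bibitem{GKRW} S. Galatius, A. Kupers and O. Randal-Williams, \emph{$E_2$-cells and mapping class groups}, Publ. Math. IH\'ES 130 (2019), 1--61.

\bibitem{GW} R. Goodman and N. R. Wallach, \emph{Symmetry, Representations, and Invariants}, Graduate Texts in Mathematics 255, Springer, 2009.

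\bibitem{Har} J. L. Harer, \emph{Stability of the homology of the mapping class groups of orientable surfaces}, Ann. of Math. 121 (1985), 215--249.

\bibitem{HVW} O. Harr, M. Vistrup and N. Wahl, \emph{Disordered arcs and Harer stability}, arXiv:2211.03858.

\bibitem{Iva} N. V. Ivanov, \emph{On the homology stability for Teichm\"uller modular groups: closed surfaces and twisted coefficients}, Contemp. Math. 150 (1993), 149--194.

\bibitem{Joh} D. Johnson, \emph{An abelian quotient of the mapping class group $\mathcal I_g$}, Math. Ann. 249 (1980), 225--242.

\bibitem{Kaw} N. Kawazumi, \emph{On the stable cohomology algebra of extended mapping class groups for surfaces}, Adv. Stud. Pure Math. 52 (2008), 383--400.

\bibitem{KM} N. Kawazumi and S. Morita, \emph{The primary approximation to the cohomology of the moduli space of curves and cocycles for the stable characteristic classes}, Math. Res. Lett. 3 (1996), 629--641.

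\bibitem{Kor} M. Korkmaz, \emph{Low-dimensional homology groups of mapping class groups: a survey}, Turkish J. Math. 26 (2002), 101--114.

\bibitem{Kos} B. Kostant, \emph{Lie algebra cohomology and the generalized Borel--Weil theorem}, Ann. of Math. 74 (1961), 329--387.

\bibitem{KRW} A. Kupers and O. Randal-Williams, \emph{On the cohomology of Torelli groups}, Forum Math. Pi 8 (2020), e7.

\bibitem{Loo} E. Looijenga, \emph{Stable cohomology of the mapping class group with symplectic coefficients and of the universal Abel--Jacobi map}, J. Algebraic Geom. 5 (1996), 135--150.

\bibitem{Ma} Z. Y. Ma, \emph{Optimal homological stability: bounding secondary terms of Cohen--Lenstra moments and $S_d$-fields over $\mathbb F_q[t]$}, arXiv:2611.23721.

\bibitem{MPPRW} J. Miller, P. Patzt, D. Petersen and O. Randal-Williams, \emph{Uniform twisted homological stability}, arXiv:2402.00354.

\bibitem{Mor} S. Morita, \emph{Generators for the tautological algebra of the moduli space of curves}, Topology 42 (2003), 787--819.

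\bibitem{RW} O. Randal-Williams, \emph{Resolutions of moduli spaces and homological stability}, J. Eur. Math. Soc. 18 (2016), 1--81.

\bibitem{Sal} M. Salvetti, \emph{The homotopy type of Artin groups}, Math. Res. Lett. 1 (1994), 565--577.

\bibitem{SSW} S. V. Sam, A. Snowden and J. Weyman, \emph{Homology of Littlewood complexes}, Selecta Math. 19 (2013), 655--698.

\bibitem{SW} I. Sierra and N. Wahl, \emph{Homological stability for symplectic groups via algebraic arc complexes}, arXiv:2411.07895.

\end{thebibliography}

\end{document}
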